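\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\XX}{\mathbb X}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fsp}{\mathfrak{sp}}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title{Large complete families of abelian varieties in positive characteristic}
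\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\A_g$ be the moduli space of principally polarized abelian varieties in characteristic $p>0$. For $g\ge 250$ and every $p$, we show that the $p$-rank zero locus is the only complete subvariety of $\A_g$ of codimension $g$. For these $g$, this answers a question of Oort, Keel and Sadun. More generally, a complete subvariety of codimension $c\le g^2/250$ and generic $p$-rank $f$ satisfies $f<g/30$ and $c\ge g+f(g-f)$.
\end{abstract}

\maketitle

\section{Introduction}

An abelian variety of $p$-rank zero cannot degenerate, and so the $p$-rank zero locus $V_0\subset\A_g$ is complete. It has codimension $g$ \cite{koblitz}, and van der Geer has shown that no complete subvariety is larger \cite{vdg}. Prompted by a remark of Oort, Keel and Sadun \cite[Question 7.2]{ks} asked:
\begin{quotation}
Is $V_0$ the only complete subvariety of $\A_g$ of codimension $g$?
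\end{quotation}
Over the complex numbers, complete subvarieties are well understood. After work of Izadi \cite{izadi}, Keel and Sadun proved that there is none of codimension $g$ when $g\ge3$. Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{gmst} have since determined the maximal dimension, which is about $g^2/16$ for large $g$.

Those arguments rest on curvature and on functional transcendence, and the existence of $V_0$ shows that their conclusions fail in characteristic $p$. Van der Geer's argument does survive, but it uses only the Chern classes of the Hodge bundle. It cannot distinguish $V_0$ from a competitor, since the two would have proportional Chern numbers.

In this paper we use a structure peculiar to characteristic $p$, namely the continuous families of isogenies inside a Newton stratum. We show (Theorem \ref{thmain}) that if $X\subset\A_g$ is complete and irreducible, of codimension $c\le g^2/250$ and generic $p$-rank $f$, then
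\begin{equation}\label{eqintro}
f<g/30\qquad\text{and}\qquad c\ge g+f(g-f).
\end{equation}
There is no restriction on $p$. In particular, the answer to the question is yes for all $g\ge250$, and a complete subvariety which meets the ordinary locus has codimension greater than $g^2/250$. We do not settle the question for smaller $g$.

Section \ref{secleaves} collects what we need about Oort's central leaves and their monodromy. In Section \ref{secstrata} we bound the growth of the Hodge bundle under $p$-power isogenies. The bound lets us raise the Newton polygon inside $X$ while keeping the $p$-rank positive.

Section \ref{secstab} proves a rigidity statement. Apart from one Newton polygon, which we exclude, a subvariety of a leaf which has full monodromy, and which is preserved by an unbounded family of isogenies of local-local type, is the whole leaf. The Chebotarev theorem supplies points fixed by such isogenies. From these we extract an invariant formal subgroup, to which the rigidity theorem of Chai and Oort applies.

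The two are combined in Section \ref{seccomplete}. In a deep enough Newton stratum, the isogeny families contain affine varieties of dimension greater than $c$. This forces $X$ to meet an isogeny class in an unbounded set, and the rigidity statement then produces a degenerating family. We finish (Section \ref{secexamples}) with examples in which \eqref{eqintro} is sharp.

\section{Leaves and their monodromy}\label{secleaves}

\subsection{Notation}

Let $k=\overline{\mathbb F}_p$, and let $\Omega$ be an algebraically closed extension of $k$ of infinite transcendence degree. We equip $\A_g$ with a symplectic level structure, of level at least $3$ and prime to $p$. It is smooth over $k$ of dimension $d_g=g(g+1)/2$. The determinant $\omega$ of the Hodge bundle extends to an ample class on the minimal compactification $\A_g^*$. Varieties are irreducible.

Let $\xi$ be a symmetric Newton polygon of height $2g$, whose first $g$ slopes are $\lambda_1\le\dots\le\lambda_g\le 1/2$. Set
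\[
d(\xi)=\sum_{i=1}^g(g+1-i)(1-2\lambda_i),\qquad h(\xi)=\sum_{i=1}^g(1-2\lambda_i),\qquad e(\xi)=\sum_{i=1}^g\lambda_i .
\]
Then
\begin{gather}
d(\xi)\le g\,h(\xi),\qquad d_g-d(\xi)\le(g+1)\,e(\xi),\label{eqpoly}\\
d(\xi_1\oplus\xi_2)=d(\xi_1)+d(\xi_2)+\sum_{i,j}\max(1-2\lambda_{1,i},\,1-2\lambda_{2,j}).\label{eqsum}
\end{gather}
(The second inequality in \eqref{eqpoly} is Chebyshev's sum inequality.)

A central leaf with Newton polygon $\xi$ is smooth of dimension $d(\xi)$, and the Newton stratum has dimension at most $(d_g+d(\xi))/2$ \cite{oortfol,hamacher}. A leaf which is not supersingular is irreducible \cite{co11}. A leaf of positive $p$-rank contains a family $E\times B$ in which $E$ runs through all ordinary elliptic curves. Its closure in $\A_g$ is therefore not complete.

The Ekedahl--Oort strata are smooth and equidimensional, and each is a union of leaves. The boundary of a stratum is a union of strata of smaller dimension, and a stratum of $p$-rank $f$ has codimension at least $g-f$ \cite{oortstrat}. On the closure of a stratum, some positive power of $\omega$ has a section which vanishes exactly on the boundary \cite{boxer,gk}.

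\subsection{Igusa varieties}

Fix a principally quasipolarized $p$-divisible group $\XX$ over $k$, with leaf $C\subset\A_g$. Let $N$ be its symplectic isocrystal over $L=W(k)[1/p]$, with Dieudonn\'e lattice $\Lambda_0$ and slope cocharacter $\nu$. The automorphism group $J$ of $N$ is the group of $\Q_p$-points of a form of the centralizer of $\nu$ in $\Sp(N)$.

The Igusa variety $\Ig$ is the pro-\'etale $\Aut(\XX)$-torsor over the perfection of $C$ which parametrizes isomorphisms $A[p^\infty]\cong\XX$ respecting polarizations. The formal group of self-quasi-isogenies of $\XX$ has the form $U\rtimes J$ with $U$ unipotent, and it acts on $\Ig$ \cite[\S4]{cs}. For a closed irreducible subset $S\subset\Ig$, let $\overline S$ be its image in $C$, and let $G_S$ be its stabilizer in $J$.

Let $\fu\subset\fsp(N)$ be the part of negative slope, with lower central series $\fu=\fu^{(1)}\supset\fu^{(2)}\supset\cdots$. An $F$-stable Lie subalgebra $\fb\subset\fu$ determines a subgroup $U(\fb)\subset U=U(\fu)$. It also determines a smooth formal scheme $V(\fb)$ with perfection $U(\fb)$, whose dimension is the sum of the absolute values of the slopes of $\fb$. If $s\in\Ig(k)$ lies over $x$, then $u\mapsto us$ identifies $V(\fu)$ with the formal completion $C^{/x}$. See \cite[\S\S4--5]{dvh} or \cite[\S2]{grammatica}.

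We evaluate these objects on rings $R=B[[T_1^{1/p^\infty},\dots,T_m^{1/p^\infty}]]$, where $B$ is a perfect domain over $k$. Two $R$-points of $\Ig$ which agree at $T=0$ differ by a unique element of $U(R)$. Indeed, the abelian schemes agree modulo some $(T_1^\epsilon,\dots,T_m^\epsilon)$, and quasi-isogenies are rigid. When $B=k$ we call $R$ a \emph{test ring}. In that case Dieudonn\'e theory \cite[\S4]{sw} expands the logarithm of $u\in U(R)$ as a series
\begin{equation}\label{eqlog}
\log u=\sum_I u_I[T]^I,\qquad u_I\in\fu ,
\end{equation}
compatibly with brackets. The span of the $u_I$ is $F$-stable, and $u\in U(\fb)(R)$ if and only if every $u_I$ lies in $\fb$.

\subsection{Monodromy}

Let $Y$ be a smooth variety with an unramified map to $C$, and let $A_{\bar\eta}$ be the geometric generic fiber. Choose $x\in Y(k)$ and a point of $\Ig$ above it. Let $\fh\subset\fsp(N)$ be the Lie algebra of the geometric monodromy group of the overconvergent isocrystal of the family. It is $F$-stable, and it is normalized by the Frobenius endomorphism $\varphi_x$ of $A_x$ over a field of definition of $Y$ and $x$. Say that $Y$, or $A_{\bar\eta}$, has \emph{full monodromy} if $\fh=\fsp(N)$.

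\begin{theorem}[D'Addezio, de Jong, van Hoften, Grammatica]\label{thmono}\hfill
\begin{enumerate}
\item The algebra $\fh$ is semisimple. After extension of scalars, $(\fh,N)$ is isomorphic to its $\ell$-adic analogue for each $\ell\ne p$. The joint commutant of $\fh$ and a sufficiently divisible power of $\varphi_x$ is $\End(A_{\bar\eta})\otimes L$.
\item If $Y$ has full monodromy, then the image of $\pi_1(Y)\to\Aut(\XX)$ is Zariski dense in $J$.
\item We have $Y^{/x}\subset V(\fb)$ if and only if $\fh\cap\fu\subset\fb$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) is \cite{da20} together with de Jong's form of Tate's theorem \cite{dj}. Part (b) follows from the parabolicity theorem \cite{da23}. For (c), the monodromy group over $Y^{/x}$ has Lie algebra $\fh\cap\fu$ by \cite[Thm.\ II]{dvh}. The two implications are then \cite[Thm.\ 6.1.1]{dvh} and \cite[Thm.\ 1.1]{grammatica}.
\end{proof}

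\begin{theorem}[Chai--Oort]\label{thrigid}
Let $\Gamma\subset\Aut(\XX)$ be a closed subgroup such that the representation of $\Lie\Gamma$ on $\fu$ has no trivial subquotient. Every reduced, irreducible, closed formal subscheme of $V(\fu)$ which is stable under $\Gamma$ has the form $V(\fb)$.
\end{theorem}

\begin{proof}
See \cite[Thm.\ 5.1]{co22}, and also \cite{chai24} and \cite[\S7]{dvh}.
\end{proof}

The hypothesis holds if $\Gamma$ is Zariski dense in $J$, or is open in a maximal torus of $J$.

\begin{lemma}\label{lemsplit}
Suppose $g\ge14$ and $\dim Y>g(g+2)/4$. Then $A_{\bar\eta}$ is isogenous to a product $A_1\times A_2$, where $A_2$ has full monodromy and dimension greater than $g/2$.
\end{lemma}

\begin{proof}
Extend scalars to $\overline L$ and write $\fh=\bigoplus\fh_i$ with $\fh_i$ simple. Let $\delta_i$ be the sum of the positive eigenvalues of $\nu$ on $\fh_i$. By Theorem \ref{thmono}(c), $\dim Y\le\sum\delta_i$.

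For each $i$, choose an irreducible summand of $N$ on which $\fh_i$ acts nontrivially. Let $E_i$ be the corresponding tensor factor, and let $n_i=\dim E_i$. The element of $\fh_i$ which induces $\operatorname{ad}\nu$ acts on $E_i$ with eigenvalues in an interval of length one. Put $w_i=n_i$ if $E_i$ is not self-dual, and $w_i=n_i/2$ otherwise. A summand which is not self-dual occurs along with its dual, so $\sum w_i\le g$. There are four cases.
\begin{itemize}
\item If $E_i$ is the standard representation of $\fsp_{2r}$, then $\delta_i\le r(r+1)/2=w_i(r+1)/2$.
\item If it is the standard representation of $\mathfrak{sl}_n$ or its dual, with $n\ge3$, then $n\le g$ and $\delta_i\le n^2/4\le w_ig/4$.
\item If it is the standard representation of $\mathfrak{so}_n$, then it has even multiplicity in $N$. Thus $n\le g$ and $\delta_i\le n^2/8\le w_ig/4$.
\item Otherwise, the tables of small representations show that $\fh_i$ has at most $2n_i$ positive roots, and so $\delta_i\le4w_i$.
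\end{itemize}
The hypothesis therefore forces the first case to occur with $r>g/2$. The corresponding $E_i$ has dimension greater than $g$, so it is itself a summand of $N$, of multiplicity one and stable under $\varphi_x$.

Let $A_2$ be the simple factor of $A_{\bar\eta}$ to which this summand belongs. By Theorem \ref{thmono}(a), $\End^0(A_2)$ is a field, and the isocrystal of $A_2$ splits into $[\End^0(A_2):\Q]$ irreducible pieces of equal dimension. One of these is $E_i$, so there is no other.
\end{proof}

\section{Points of positive $p$-rank}\label{secstrata}

The next lemma shows that a large complete variety cannot lose its $p$-rank along the whole of an ample divisor. The proof compares two rates of growth under $p$-power isogenies. A comparison of this kind is made on Hilbert modular surfaces in \cite{ahs}.

\begin{lemma}\label{lemgrowth}
Let $a\ge1$, and let $W\subset\A_g$ be a complete variety of generic $p$-rank at least $a$. Suppose that a positive power of $\omega|_W$ has a section all of whose zeros have $p$-rank less than $a$. Then $\dim W\le3ag$.
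\end{lemma}

\begin{proof}
Let $d=\dim W$ and $r=d_g-d$. Implied constants will be independent of $n$.

Let $M_n$ parametrize pairs $(A,K)$, where $K\subset A$ is \'etale locally isomorphic to $\mu_{p^n}^a$. It is separated and \'etale over $\A_g$, with fibers of cardinality at most $p^{agn}$. The isogeny $(A/K)^\vee\to A^\vee\cong A$ is \'etale, so $K$ lifts uniquely to $(A/K)^\vee$. Let $A'$ be the quotient of $(A/K)^\vee$ by this lift. It comes with an \'etale isogeny $A'\to A/K$. The polarization of $A$ induces a principal polarization of $A'$; this is clear on the ordinary locus, and extends because $M_n$ is normal.

Let $\overline M_n$ be the normalization of $\A_g^*\times\A_g^*$ in $M_n$ under $(A,K)\mapsto(A,A')$. By Zariski's main theorem, $M_n$ is open in $\overline M_n$. Let $\omega_1$ and $\omega_2$ be the two pullbacks of $\omega$; both are nef. Choose $\mu_{p^\infty}^a$ inside the geometric generic fiber over $W$. Its $p^n$-torsion $K_n$ gives a point of $M_n$, whose closure in $\overline M_n$ we call $W_n$. We estimate $\omega_2^d\cdot W_n$ in two ways.

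\emph{Upper bound.} Let $Q$ be the component of $\overline M_n$ which contains $W_n$. In characteristic zero, consider the Hecke correspondence of the element of $\Sp_{2g}(\Q_p)$ with eigenvalues $p^n$ and $p^{-n}$, each $a$ times, and $1$ otherwise. It has degree $O(p^{2agn})$, and $\omega_1=\omega_2$ on it. Canonical lifting of ordinary points shows that $Q$ maps onto a component of the special fiber of its flat closure. This map has degree at most $p^{agn}$. Since intersection numbers are constant in flat families and the $\omega_i$ are nef,
\[
\omega_1^r\,\omega_2^d\cdot Q=O(p^{3agn}).
\]
Fix $r$ hypersurfaces in $\A_g^*$, with classes proportional to $\omega$, whose intersection is proper and has $W$ as a component. Cut $Q$ by their pullbacks in turn, keeping at each step a component which contains $W_n$. These intersections are proper because $M_n\to\A_g$ is \'etale, and we end with $W_n$. By nefness,
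\begin{equation}\label{equpper}
\omega_2^d\cdot W_n=O(p^{3agn}).
\end{equation}

\emph{Lower bound.} Pass to a normal projective alteration of $W_n$ over which $K_1\subset\dots\subset K_n$ extend to finite flat subgroups of $A$ and $A'$ extends to an abelian scheme. The group $K_i/K_{i-1}$ has height one. Let $\mathfrak l_i$ be its Lie algebra, and let $D_i$ be the divisor of the determinant of the $p$-th power map $\mathfrak l_i^{(p)}\to\mathfrak l_i$. From the exact sequences
\[
0\to\mathfrak l_i\to\Lie(A/K_{i-1})\to\Lie(A/K_i)\to\mathfrak l_i^{(p)}\to0
\]
we obtain $\omega(A/K_n)=\omega_1+D_1+\dots+D_n$.

Frobenius induces a generic isomorphism $\psi:\mathfrak l_{i+1}\to\mathfrak l_i^{(p)}$ of $p$-Lie algebras. Taking determinants gives $D_{i+1}=pD_i+(p-1)\operatorname{div}(\det\psi)\ge pD_i$. The support of $D_1$ contains every point of $p$-rank less than $a$, and we may assume that $D_1$ is pulled back from a fixed alteration of $W$. By hypothesis, then, the class $D_1-\epsilon\omega_1$ is effective for some rational $\epsilon>0$ independent of $n$. Moreover $\omega_2-\omega(A/K_n)$ is effective, since $A'\to A/K_n$ is generically \'etale.

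Thus $\omega_2-\epsilon p^{n-1}\omega_1$ is an effective difference of nef classes, and
\[
\omega_2^d\cdot W_n\ge(\epsilon p^{n-1})^d\,\omega^d\cdot W .
\]
Compare this with \eqref{equpper} and let $n\to\infty$.
\end{proof}

\begin{proposition}\label{propdeep}
Let $X\subset\A_g$ be a complete variety of codimension $c$ and generic $p$-rank $f$. Let $1\le a\le f$, and let $j\ge0$ satisfy $\dim X-j>3ag$. Then there is a central leaf $C$, with Newton polygon $\xi$ of $p$-rank at least $a$, such that
\begin{enumerate}
\item $e(\xi)\ge j/(g+1)$ and $d(\xi)\ge d_g-2(c+j)$; and
\item $X\cap C$ has a component of dimension at least $d(\xi)-(c-g+f)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct varieties $X=X_0\supset X_1\supset\dots\supset X_j$, each a divisor in its predecessor and each of generic $p$-rank at least $a$. Let $\Sigma_i$ be the Ekedahl--Oort stratum containing the generic point of $X_i$. By Lemma \ref{lemgrowth}, the section which cuts out the boundary of $\Sigma_i$ vanishes at a point of $X_i$ of $p$-rank at least $a$. Let $X_{i+1}$ be a component of its zero locus through that point.

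We have $\dim\Sigma_{i+1}<\dim\Sigma_i$ and $\dim\Sigma_0\le d_g-g+f$. Hence $X_j\cap\Sigma_j$ has codimension at most $c-g+f$ in $\Sigma_j$. Let $C$ be the leaf through a general closed point of $X_j$. Since $\Sigma_j$ is smooth and contains $C$, we obtain (b).

For (a), the inequality $d(\xi)\le\dim\Sigma_j\le d_g-j$ and \eqref{eqpoly} give the first claim. The second follows from $d_g-c-j=\dim X_j\le(d_g+d(\xi))/2$.
\end{proof}

\section{Subvarieties with unbounded stabilizer}\label{secstab}

In this section we assume that $\XX$ has positive $p$-rank. If the $p$-rank is one, we also assume that $\XX$ has a slope other than $0$, $1/2$ and $1$.

\begin{theorem}\label{thstab}
Let $S\subset\Ig$ be closed and irreducible, and suppose that the smooth locus of $\overline S$ has full monodromy. Suppose that $G_S$ contains an unbounded sequence whose action on the slope zero part of $N$ is bounded. Then $\overline S=C$.
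\end{theorem}

Let $Y$ be the smooth locus of $\overline S$, and let $S^\circ$ be the part of $S$ above it. The group $\Gamma=G_S\cap\Aut(\XX)$ is the image of $\pi_1(Y)$. It is Zariski dense in $J$, and so it contains an open subgroup of $J^{\rm der}$. For a point $s$ of $S^\circ$, set
\[
Z(s)=\{u\in U: us\in S\}.
\]
If $s$ is a $k$-point lying over $x$, then $Z(s)$ is the perfection of $Y^{/x}$.

\subsection{Fixed points}

Given a maximal torus $H\subset J$ and $\gamma\in H$, let $v(\gamma)$ be the rational cocharacter which records the $p$-adic valuations of the eigenvalues of $\gamma$. We use the same notation for symplectic similitudes which commute with $H$.

\begin{lemma}\label{lemfixed}
There exist a maximal torus $H\subset J$, an element $\gamma\in H$, and a Zariski dense set of points $s\in S^\circ(k)$, such that:
\begin{enumerate}
\item $\chi=v(\gamma)$ is nonzero, but is trivial on the parts of $N$ of slopes $0$ and $1$;
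\item for each of these $s$, the set $Z(s)$ is normalized by automorphisms $\alpha$ and $\varphi$ of the isocrystal $N$ which commute with $H$, where $v(\alpha)$ is a positive multiple of $\chi$ and $v(\varphi)$ is a positive multiple of $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta$ be the intersection of $\Aut(\XX)$ with the center of $J$. Then $\Gamma\Delta$ and $G_S\Delta$ are open in $J$. The stabilizer in $G_S\Delta$ of the slope zero part of $\Lambda_0$ is open and, by hypothesis, unbounded. It therefore contains an element with an eigenvalue which is not a unit \cite[Lemma 1]{prasad}. After a small perturbation, this element $\gamma$ is regular semisimple. Let $H$ be the maximal torus containing it.

Descend $Y$ and $\XX$ to a field $\mathbb F_q$ over which the Frobenius of $\XX$ is $q^{\nu}$. Enlarge $q$ so that the arithmetic monodromy group of $\Ig$ over $Y$ lies in $\Gamma\Delta$. For $x\in Y(\mathbb F_{q^n})$, the form $A_x[p^\infty]$ of $\XX$ is classified by a Frobenius class $\theta_x$ in this group, and $\varphi_x=q^{n\nu}\theta_x$. We now prescribe this form by means of the Chebotarev theorem, as is done for whole leaves in \cite[\S4]{achter}. The elements which are $\Gamma$-conjugate to an element with centralizer $H$ contain a nonempty open subset of the arithmetic monodromy group. So, for a Zariski dense set of $x$, there is an $s\in S^\circ(k)$ above $x$ at which $\varphi=\varphi_x$ has centralizer $H$ in $J$. These $s$ are dense in $S$, because $S\to\overline S$ is integral. Conjugation by $\varphi$ is the Frobenius map of $C^{/x}$, so it preserves $Z(s)$.

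By Tate's theorem, $H=I(\Q_p)$, where $I$ is the unitary group of $\End^0_{\mathbb F_{q^n}}(A_x)$. Since $I(\mathbb R)$ is compact, the $p$-power quasi-isogenies in $I(\Q)$ which respect the level structure form a cocompact subgroup of $H$. One of them, $\alpha$, is thus as close as we like to a positive power of $\gamma$. In particular we may take $\alpha\in G_S\Delta$, with $v(\alpha)$ as required. Then $\alpha s=s$ and $\alpha S$ lies over $\overline S$. Hence $\alpha$ normalizes $Z(s)$.
\end{proof}

\subsection{Product structure}

Each root $\beta$ of $H$ in $\fu$ has a \emph{ratio} $\langle\beta,\chi\rangle/\langle\beta,\nu\rangle$. For an interval $I\subset\Q$, let $\fu_I$ be the sum of the root spaces with ratio in $I$. The ratio of a sum of two roots is a weighted mean of their ratios, with positive weights. So $\fu_I$ is an $F$-stable subalgebra; put $U_I=U(\fu_I)$. If $t$ is the least or greatest ratio occurring in $I$, the projection $\fu_I\to\fu_t$ gives a homomorphism $r_t:U_I\to U_t$ with kernel $U_{I\smallsetminus t}$. Put $Z_t(s)=Z(s)\cap U_t$.

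The next two lemmas are modelled on the ``high entropy'' argument of Einsiedler and Katok \cite{ek} in homogeneous dynamics.

\begin{lemma}\label{lemproduct}
Let $R$ be a test ring and let $s\in S^\circ(R)$.
\begin{enumerate}
\item If $t\ne t'$ and $x\in Z_t(s)$, then $Z_{t'}(xs)=Z_{t'}(s)$.
\item Let $u\in Z(s)$, and write $u=u_{t_m}\cdots u_{t_1}$ with $u_{t_i}\in U_{t_i}$ and $t_1<\dots<t_m$. Then $u_{t_i}\in Z_{t_i}(s)$ for all $i$.
\item If $t\ne t'$, $x\in Z_t(s)$ and $y\in Z_{t'}(s)$, then $y^{-1}x^{-1}yx\in Z(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a morphism of formal schemes $\kappa:U\to U$ \emph{admissible} if $\kappa(Z(s))\subset Z(s)$ for all $R$ and $s$. It suffices to check this for a dense set of $s\in S^\circ(k)$. To see this, take an affine open $\operatorname{Spec}B\subset S^\circ$ above an open subset of $Y$ with \'etale coordinates. The universal pair $(s,u)$ with $u\in Z(s)$ is defined over $B[[T^{1/p^\infty}]]$, where $T$ is the difference of the coordinates of $us$ and $s$. For an equation $\phi$ of $S$, the coefficients of the series $\phi(\kappa(u)s)$ vanish on a dense set, and so they are zero.

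Composites of admissible maps are admissible. If $\kappa$ is admissible, then so is $u\mapsto\kappa(u^{-1})u$, as one sees by applying $\kappa$ at the point $us$.

We claim that for each $I$ there is an admissible retraction $\kappa_I:U\to U_I$. Start from the identity, and suppose that $\kappa_I$ is given. Let $t$ be an extreme ratio in $I$, and let $s$, $\alpha$ and $\varphi$ be as in Lemma \ref{lemfixed}. For suitable integers $m$ and $n$, the eigenvalues of $\sigma=\alpha^m\varphi^n$ are units on $\fu_t$ and have positive valuation on $\fu_{I\smallsetminus t}$. A sequence of powers of $\sigma$ thus converges on $U_I$ to $r_t$. Since $Z(s)$ is closed and stable under $\sigma$, the map $r_t\kappa_I$ preserves $Z(s)$, and is therefore admissible. It follows that
\[
u\mapsto r_t(\kappa_Iu)^{-1}\,\kappa_Iu
\]
is an admissible retraction onto $U_{I\smallsetminus t}$. This proves the claim. It also proves that, for every $R$ and $s$,
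\begin{equation}\label{eqretract}
r_t\bigl(Z(s)\cap U_I\bigr)\subset Z(s).
\end{equation}

Now let $x\in Z_t(s)$ and $y\in Z_{t'}(s)$. Then $yx^{-1}\in Z(xs)$, and \eqref{eqretract}, for the interval with endpoints $t$ and $t'$, gives $y\in Z(xs)$. Part (a) follows by symmetry. For (b), we have $u_{t_1}\in Z(s)$ by \eqref{eqretract}; replace $s$ by $u_{t_1}s$, repeat, and use (a). For (c), part (a) shows that $yxs\in S$. Both $x^{-1}$ and $y^{-1}$ then lie in $Z(yxs)$, and one more application of (a) finishes the proof.
\end{proof}

\begin{lemma}\label{lemsubgroup}
There is a subalgebra $\fb\subset\fu$, stable under $F$ and $J$ and not contained in $\fu^{(3)}$, such that $V(\fb)\subset Y^{/x}$ for every $x\in Y(k)$.
\end{lemma}

\begin{proof}
We first show that $[\fu_t,\fu_{t'}]\not\subset\fu^{(3)}$ for some $t\ne t'$. The isocrystal $N$ has at least three slopes, since $\chi\neq0$. Let $\varepsilon,\varepsilon',\varepsilon''$ be weights of $H$ on three consecutive slope parts. The root spaces for $\varepsilon-\varepsilon'$ and $\varepsilon'-\varepsilon''$ have nonzero bracket modulo $\fu^{(3)}$. If the two ratios were always equal, all roots in $\fu/\fu^{(2)}$ would have the same ratio, and hence so would all roots in $\fu$. The roots joining slopes $0$ and $1$ have ratio zero, so this would force $\chi=0$.

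Fix $s_0\in S^\circ(k)$, and let $z(T)$ be the universal point of $Z(s_0)$, with factors $z_\tau(T)$ as in Lemma \ref{lemproduct}(b). By Theorem \ref{thmono}(c), the coefficients \eqref{eqlog} of $\log z$ span $\fu/\fu^{(2)}$. Hence those of $\log z_\tau$ span the image of $\fu_\tau$. Using two disjoint sets of variables, put
\[
x=z_t(T),\qquad y=z_{t'}(T'),\qquad w=y^{-1}x^{-1}yx .
\]
Modulo $\fu^{(3)}$, the coefficients of $\log w$ are the brackets of those of $\log y$ with those of $\log x$. So $w\notin U(\fu^{(3)})$, and some factor $w_\tau$ of $w$ lies outside $U(\fu^{(3)})$. Here $\tau$ is strictly between $t$ and $t'$.

Let $s=us_0$ be any point of $S$ which reduces to $s_0$, with values in a larger test ring. By Lemma \ref{lemproduct}(a) and (b),
\[
Z_\tau(s)=Z_\tau(s_0)\,u_\tau^{-1}=Z_\tau(u_\tau s_0).
\]
Both $x$ and $y$ lie in $Z(u_\tau s_0)$ by (a). Hence so does $w$ by (c), and so does $w_\tau$ by (b). We conclude that $w_\tau s\in S$. The formal neighborhood of $s_0$ is Zariski dense in $S$, so $w_\tau\in Z(s)$ for every $s\in S^\circ(k)$.

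Each $s\in S^\circ(k)$ identifies a formal completion of $Y$ with a closed formal subscheme of the Noetherian formal scheme $V(\fu)$. The intersection of all these subschemes is stable under $\Gamma$ and contains the image of $w_\tau$. Take a reduced irreducible component containing that image. It is stable under an open subgroup of $\Gamma$, so by Theorem \ref{thrigid} it is some $V(\fb)$. By Zariski density, $\fb$ is stable under $J$.
\end{proof}

\subsection{Proof of Theorem \ref{thstab}}

Let $\fb$ be as in Lemma \ref{lemsubgroup}. Over $\overline L$, the $J$-module $\fu$ is a multiplicity-free sum of irreducible modules. These have the form $\Hom(N_\lambda,N_\mu)$ with $\lambda+\mu\ne1$, or $\Sym^2N_\lambda$, where $N_\lambda$ is the part of slope $\lambda$. Such a module contains a short root, for any maximal torus of $J$, unless it is $\Sym^2N_0$ and the $p$-rank is one. In that case there are at least four slopes by assumption, and $\Sym^2N_0\subset\fu^{(3)}$. Thus $\fb$ contains a short root space.

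We choose $x\in Y(k)$ such that the characteristic polynomial of $\varphi_x$ has Galois group equal to the Weyl group of $\Sp_{2g}$. This is possible by the method of \cite{chavdarov,pr}. To each conjugacy class of the Weyl group assign a different prime $\ell\neq p$, and an unramified maximal torus of that type over $\Q_\ell$. The geometric monodromy group is open in the product of these $\Sp_{2g}(\Q_\ell)$. By the Chebotarev theorem, some $\varphi_x$ is regular of the assigned type at each $\ell$. Its Galois group meets every conjugacy class, and so it is the whole Weyl group.

It follows that each power of $\varphi_x$ is Zariski dense in a maximal torus of ${\rm GSp}(N)$. It also follows that $E=\End^0(A_x)$ is a CM field of degree $2g$, whose only proper subfields are $\Q$ and the maximal totally real subfield $E_0$.

Let $Y_0\subset\overline S$ be the Zariski closure of $V(\fb)\subset C^{/x}$. We apply Chai's local stabilizer principle \cite{chai95}. Let $\tau\in E$ satisfy $\tau\bar\tau=1$, induce an automorphism of $A_x[p^\infty]$, and respect the level structure. It defines a branch of a prime-to-$p$ Hecke correspondence which fixes $x$ and preserves $V(\fb)$. It carries a formal branch of $Y_0$ containing $V(\fb)$ to a branch of some variety of the same dimension. That variety contains $V(\fb)$, and so it is $Y_0$.

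By weak approximation, the closure of the set of such $\tau$ is open in a maximal torus of $J$. An open subgroup of this torus therefore stabilizes a branch of $Y_0$ which contains $V(\fb)$. By Theorem \ref{thrigid}, this branch is some $V(\fb')$. In particular, the normalization of $Y_0$ is smooth and unramified over $C$ near the corresponding point. Let $\fh_0$ be its monodromy algebra there. Theorem \ref{thmono}(c) gives
\[
\fb\subset\fb'=\fh_0\cap\fu .
\]

The algebra $\fh_0$ is normalized by the maximal torus containing $\varphi_x$. A proper reductive subalgebra of $\fsp_{2g}$ of maximal rank acts reducibly on the standard representation. So if $\fh_0\ne\fsp(N)$, then Theorem \ref{thmono}(a) shows that the generic endomorphism algebra over $Y_0$ is a subfield of $E$ other than $\Q$. Then $\fh_0$ commutes with $E_0$ and has only long roots, which contradicts $\fb\subset\fh_0$. Hence $\fb'=\fu$, and $Y_0=C$. \qed

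\section{Complete subvarieties}\label{seccomplete}

\subsection{Intersections with isogeny classes}

Let $\M$ be the perfect scheme of self-dual Dieudonn\'e lattices in $N$; it is the perfection of the reduced Rapoport--Zink space \cite[\S3]{zhu}. The lattices between $p^r\Lambda_0$ and $p^{-r}\Lambda_0$ form the perfection $\M_r$ of a projective scheme, and $\M=J\cdot\M_r$ for large $r$ \cite{rz}. Modifying an abelian variety according to a lattice gives a morphism
\[
\Ig\times\M\to\A_g,\qquad(s,\Lambda)\mapsto A_{s,\Lambda},
\]
which is invariant under the diagonal action of $J$ \cite{oortfol,cs}.

Fix a closed subvariety $X\subset\A_g$ of codimension $c$. For $s\in\Ig(\Omega)$, let
\[
X_s=\{\Lambda\in\M(\Omega):A_{s,\Lambda}\in X\},
\]
and let $\delta(s)$ be the dimension of the closure of $s$ in $\Ig$.

\begin{lemma}\label{lemfinite}
Among the points with $X_s\ne\emptyset$, choose $s$ with $\delta(s)$ maximal. Let $S$ be its closure. Then $X_s\subset G_S\cdot\M_{r'}(\Omega)$ for some $r'$.
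\end{lemma}

\begin{proof}
Choose $r$ with $\M=J\cdot\M_r$, and an open subgroup $K\subset\Aut(\XX)$ which acts trivially on $\M_r$. The locus $\Sigma$ of points $s'$ for which $X_{s'}$ meets $\M_r$ is closed and $K$-stable. Its image in the Noetherian space $\Ig/K$ has finitely many components, all of dimension at most $\delta(s)$.

Let $\Lambda\in X_s$, and choose $\gamma\in J$ with $\gamma\Lambda\in\M_r$. Then $\gamma S\subset\Sigma$, so the image of $\gamma S$ is one of these components. Two translates of $S$ with the same image are $K$-conjugate. Hence $\gamma$ lies in one of finitely many double cosets $K\gamma_iG_S$, and $\Lambda\in\bigcup_iG_S\gamma_i^{-1}\M_r$.
\end{proof}

The dimension count in the next lemma is of the type used by G\"ortz, Haines, Kottwitz and Reuman \cite{ghkr} for affine Deligne--Lusztig varieties.

\begin{lemma}\label{lemescape}
Let $N_+\subset N$ be an isotropic subisocrystal with slopes in $[1/2,1)$. Put $N_-=N/N_+^\perp$, and let $e$ be the sum of the slopes of $N_-$. Suppose that $e(e+1)/2>c$. Then for each $\Lambda\in X_s$ there is a $\Lambda'\in X_s$ which has the same slope zero part as $\Lambda$, and whose image in $N_-$ is strictly contained in that of $\Lambda$.
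\end{lemma}

\begin{proof}
We work over $\Omega$. Let $\Lambda_+=\Lambda\cap N_+$, and let $\Lambda_-$ be the image of $\Lambda$ in $N_-$. These lattices are dual to each other. Let $\fn\subset\fsp(N)$ consist of the maps which factor as $N\to N_-\to N_+$. It is the space of symmetric bilinear forms on $N_-$, and the product of any two of its elements is zero. The operator $\Phi(n)=FnF^{-1}$ on $\fn$ has nonnegative slopes. Put
\[
\fn_0=\{n:n\Lambda\subset\Lambda\},\qquad\fn_1=\{n:nF\Lambda\subset\Lambda\}.
\]
Then $\fn_0+\Phi\fn_0\subset\fn_1$. Since $\Lambda_-/F\Lambda_-$ is a vector space of dimension $e$, the quotient $\fn_1/\fn_0$ has length $e(e+1)/2$.

Choose a $\Phi$-stable lattice $\fn_2\supset\fn_1$. Let $P$ be the identity component of the kernel of
\[
\Phi-1:\fn_2/\fn_0\to\fn_2/\fn_1 .
\]
It is a perfect affine algebraic group of dimension at least $e(e+1)/2$. For $n\in P$, the lattice $(1+n)\Lambda$ is self-dual. It is stable under $F$, because $(\Phi n-n)F\Lambda\subset\Lambda$, and so by duality it is a Dieudonn\'e lattice. We obtain a morphism $P\to\M$.

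Since $\A_g$ is smooth and $\dim P>c$, the preimage of $X_s$ in $P$ contains a curve. Choose a place of this curve with no center on $P$, and let $\mathcal O\subset K$ be its perfect valuation ring. By properness, the lattice $(1+n)\Lambda$ over $K$ extends to a lattice $\widetilde\Lambda$ over $\mathcal O$. Its special fiber $\Lambda'$ lies in $X_s$ and has the same slope zero part as $\Lambda$. The image of $\Lambda'$ in $N_-$ is contained in $\Lambda_-$.

Suppose that this image were all of $\Lambda_-$. By Nakayama's lemma, $\widetilde\Lambda$ would surject onto $\Lambda_-\otimes W(\mathcal O)$. For $x\in\Lambda$, choose $y\in\widetilde\Lambda$ with the same image in $N_-$. Then
\[
nx-(y-x)\in(\Lambda\cap N_+^\perp)\otimes W(K).
\]
Apply a projection of $\Lambda\cap N_+^\perp$ onto $\Lambda_+$. We find that $nx$ lies in $N_+\otimes W(\mathcal O)+\Lambda_+\otimes W(K)$. So $n$ modulo $\fn_0$ is defined over $\mathcal O$, contrary to the choice of place.
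\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thmain}
Over an algebraically closed field of characteristic $p>0$, let $X\subset\A_g$ be a complete variety of codimension $c\le g^2/250$ and generic $p$-rank $f$. Then $f<g/30$ and $c\ge g+f(g-f)$.
\end{theorem}

\begin{proof}
After spreading out and specializing, we may assume that the field is $k$. By \cite{vdg} we have $c\ge g$. Thus $g\ge250$, and we may assume that $f\ge1$.

\emph{Choice of a leaf.} Put $a=\min(f,\lceil g/30\rceil)$ and $j=\lceil0.11\,g(g+1)\rceil\le0.111\,g^2$. Then $\dim X-j\ge0.385\,g^2>3ag$. Let $C$ and $\xi$ be given by Proposition \ref{propdeep}, and let $s$ and $S$ be as in Lemma \ref{lemfinite}. We have $e(\xi)\ge0.11\,g$ and
\begin{equation}\label{eqdelta}
\delta(s)\ge d(\xi)-(c-g+f)\ge d_g-3c-2j>g(g+2)/4 .
\end{equation}

\emph{Splitting off a small factor.} By Lemma \ref{lemsplit}, $A_s$ is isogenous to $A_1\times A_2$, where $A_i$ has dimension $g_i$, with $g_2>g/2$, and $A_2$ has full monodromy. We allow $g_1=0$. Let $N=N_1\oplus N_2$ and $\xi=\xi_1\oplus\xi_2$ be the corresponding decompositions. We may choose each $A_i$ to be principally polarized, compatibly with $A_s$, and with $p$-divisible group defined over $k$. We obtain points $s_i$ of the corresponding Igusa varieties, with closures $S_i$, and $\delta(s)\le\delta(s_1)+\delta(s_2)$.

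Since $A_s$ is isogenous to a point of $X$, each $A_i$ has good reduction at every valuation of $\Omega$ over $k$. Therefore
\begin{equation}\label{eqcomplete}
\text{the closure of }\overline S_i\text{ in }\A_{g_i}\text{ is complete.}
\end{equation}

We have $d(\xi_1)\le g(g+2)/8$, and so $d(\xi_2)>g^2/8$ by \eqref{eqdelta}. Then $h(\xi_2)>g/8$ by \eqref{eqpoly}. Let $f_1$ be the $p$-rank of $A_1$. From \eqref{eqsum} and \eqref{eqdelta},
\begin{equation}\label{eqcodim}
c-g+f\ \ge\ f_1g_2+(g_1-f_1)\,h(\xi_2)+\bigl(d(\xi_1)-\delta(s_1)\bigr).
\end{equation}
In particular $c\ge g_1h(\xi_2)$, and so $g_1\le0.032\,g<g/30$.

\emph{The large factor has $p$-rank zero.} Let $N_+\subset N_2$ be the sum of the parts with slope in $(1/2,1)$ and a maximal isotropic subisocrystal of the part of slope $1/2$. In the notation of Lemma \ref{lemescape},
\[
e\ge e(\xi_2)-\tfrac12\ge0.11\,g-\tfrac12g_1-\tfrac12\ge0.092\,g .
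\]
Hence $e(e+1)/2>g^2/250\ge c$. Repeated use of that lemma gives a sequence in $X_s$ with constant slope zero part and strictly decreasing images in $N_-$. By Lemma \ref{lemfinite}, $G_S$ contains a sequence $(\gamma_i)$ which is bounded on the slope zero part of $N$, and for which the images of $\gamma_i\Lambda_0$ in $N_-$ are unbounded.

For any $\gamma\in G_S$, the points $s$ and $\gamma s$ are conjugate under $\Aut(\Omega/k)$. Since $A_2$ is the only simple factor of $A_s$ of dimension greater than $g/2$, the element $\gamma$ preserves $N_1$ and $N_2$. Moreover, $\gamma s_2$ differs from a conjugate of $s_2$ only by a prime-to-$p$ quasi-isogeny of bounded degree and a change of level structure. So the orbit of $S_2$ under $G_S$ is finite.

After passing to a subsequence, we may assume that $\gamma_iS_2$ is constant. The elements $\gamma_1^{-1}\gamma_i$ then stabilize $S_2$. They are unbounded on $N_2$ and bounded on its slope zero part. Also $\xi_2$ is not the polygon excluded in Section \ref{secstab}, since $d(\xi_2)>g_2$. If $A_2$ had positive $p$-rank, Theorem \ref{thstab} would show that $\overline S_2$ is a whole leaf. This contradicts \eqref{eqcomplete}.

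\emph{Conclusion.} We now have $a\le f_1\le g_1<g/30$. Hence $a=f=f_1$, and $f<g/30$. Inequality \eqref{eqcodim} becomes
\[
c-g+f\ \ge\ f(g-f)+(g_1-f)\bigl(h(\xi_2)-f\bigr)+\bigl(d(\xi_1)-\delta(s_1)\bigr).
\]
If $g_1>f$, then the middle term is at least $g/8-g/30>f$. If $g_1=f$, then $A_1$ is ordinary, and the last term is at least $f$ by \eqref{eqcomplete} and \cite{vdg}. In either case $c\ge g+f(g-f)$.
\end{proof}

\begin{corollary}\label{corunique}
For $g\ge250$ and every prime $p$, the only complete subvariety of $\A_g$ of codimension $g$ is $V_0$.
\end{corollary}

\begin{proof}
Such a subvariety has $f=0$ by Theorem \ref{thmain}, and $V_0$ is irreducible \cite{co11}.
\end{proof}

\section{Examples and complements}\label{secexamples}

We record the cases in which Theorem \ref{thmain} is visibly sharp, and what it says at the opposite extreme.

\subsection{Small $p$-rank}

Let $E$ be an ordinary elliptic curve. The products $E\times B$, with $B$ of dimension $g-1$ and $p$-rank zero, form a complete subvariety of codimension $2g-1$. For $g\ge500$, Theorem \ref{thmain} shows that every complete subvariety of smaller codimension lies in $V_0$. So for these $g$, the maximal dimension of a complete subvariety not contained in $V_0$ is exactly $(g-1)(g-2)/2$.

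The bound is also attained for $f=2$. A general complete intersection curve in $\A_2^*$ misses the boundary and is generically ordinary. Its product with the $p$-rank zero locus of $\A_{g-2}$ has codimension $3g-4=g+2(g-2)$.

\subsection{The ordinary locus}

A complete subvariety with generic $p$-rank at least $g/30$ has codimension greater than $g^2/250$. This applies in particular to one which meets the ordinary locus. Thus generically ordinary families, like complex ones \cite{gmst}, have codimension quadratic in $g$, although our constant is much smaller than the complex one.

\subsection{Small $g$}

We have not optimized the constant $250$. Some lower bound on $g$ is needed in Corollary \ref{corunique}, as the curves in $\A_2$ above show. The method needs a considerably larger one, since the Newton polygon must be deep enough for Lemma \ref{lemescape} and yet shallow enough for Lemma \ref{lemsplit}.

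\begin{thebibliography}{99}

\bibitem{achter} J.~D. Achter. The distribution of torsion subschemes of abelian varieties. arXiv preprint, 2014.

\bibitem{ahs} Asvin G., Q.~He, and A.~N. Shankar. Just-likely intersections on Hilbert modular surfaces. {\em Math. Ann.}, 2024.

\bibitem{boxer} G.~Boxer. {\em Torsion in the coherent cohomology of Shimura varieties and Galois representations}. PhD thesis, Harvard University, 2015.

\bibitem{cs} A.~Caraiani and P.~Scholze. On the generic part of the cohomology of compact unitary Shimura varieties. {\em Ann. of Math.}, 186:649--766, 2017.

\bibitem{chai95} C.-L. Chai. Every ordinary symplectic isogeny class in positive characteristic is dense in the moduli. {\em Invent. Math.}, 121:439--479, 1995.

\bibitem{chai24} C.-L. Chai. Tate-linear formal varieties. {\em Taiwanese J. Math.}, 28:211--248, 2024.

\bibitem{co11} C.-L. Chai and F.~Oort. Monodromy and irreducibility of leaves. {\em Ann. of Math.}, 173:1359--1396, 2011.

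\bibitem{co22} C.-L. Chai and F.~Oort. Tate-linear formal varieties and orbital rigidity. Chapter 11 of {\em Hecke orbits}, version of July 2022.

\bibitem{chavdarov} N.~Chavdarov. The generic irreducibility of the numerator of the zeta function in a family of curves with large monodromy. {\em Duke Math. J.}, 87:151--180, 1997.

\bibitem{da20} M.~D'Addezio. The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals. {\em Selecta Math.}, 26, 2020.

\bibitem{da23} M.~D'Addezio. Parabolicity conjecture of $F$-isocrystals. {\em Ann. of Math.}, 198:619--656, 2023.

\bibitem{dvh} M.~D'Addezio and P.~van Hoften. Hecke orbits on Shimura varieties of Hodge type. arXiv:2205.10344.

\bibitem{dj} A.~J. de Jong. Homomorphisms of Barsotti--Tate groups and crystals in positive characteristic. {\em Invent. Math.}, 134:301--333, 1998.

\bibitem{ek} M.~Einsiedler and A.~Katok. Invariant measures on $G/\Gamma$ for split simple Lie groups. {\em Comm. Pure Appl. Math.}, 56:1184--1221, 2003.

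\bibitem{vdg} G.~van der Geer. Cycles on the moduli space of abelian varieties. In {\em Moduli of curves and abelian varieties}, pages 65--89. Vieweg, 1999.

\bibitem{gk} W.~Goldring and J.-S. Koskivirta. Strata Hasse invariants, Hecke algebras and Galois representations. {\em Invent. Math.}, 217:887--984, 2019.

\bibitem{ghkr} U.~G\"ortz, T.~Haines, R.~Kottwitz, and D.~Reuman. Dimensions of some affine Deligne--Lusztig varieties. {\em Ann. Sci. \'Ecole Norm. Sup.}, 39:467--511, 2006.

\bibitem{grammatica} L.~Grammatica. Monodromy of Tate-linear varieties. arXiv:2610.13827.

\bibitem{gmst} S.~Grushevsky, G.~Mondello, R.~Salvati Manni, and J.~Tsimerman. Compact subvarieties of the moduli space of complex abelian varieties. arXiv:2404.06009.

\bibitem{hamacher} P.~Hamacher. The geometry of Newton strata in the reduction modulo $p$ of Shimura varieties of PEL type. {\em Duke Math. J.}, 164:2809--2895, 2015.

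\bibitem{izadi} E.~Izadi. Density and completeness of subvarieties of moduli spaces of curves or abelian varieties. {\em Math. Ann.}, 310:221--233, 1998.

\bibitem{ks} S.~Keel and L.~Sadun. Oort's conjecture for $A_g\otimes\mathbb C$. {\em J. Amer. Math. Soc.}, 16:887--900, 2003.

\bibitem{koblitz} N.~Koblitz. $p$-adic variation of the zeta-function over families of varieties defined over finite fields. {\em Compositio Math.}, 31:119--218, 1975.

\bibitem{oortstrat} F.~Oort. A stratification of a moduli space of abelian varieties. In {\em Moduli of abelian varieties}, pages 345--416. Birkh\"auser, 2001.

\bibitem{oortfol} F.~Oort. Foliations in moduli spaces of abelian varieties. {\em J. Amer. Math. Soc.}, 17:267--296, 2004.

\bibitem{prasad} G.~Prasad. Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits. {\em Bull. Soc. Math. France}, 110:197--202, 1982.

\bibitem{pr} G.~Prasad and A.~Rapinchuk. Existence of irreducible $\mathbb R$-regular elements in Zariski-dense subgroups. {\em Math. Res. Lett.}, 10:21--32, 2003.

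\bibitem{rz} M.~Rapoport and Th.~Zink. A finiteness theorem in the Bruhat--Tits building: an application of Landvogt's embedding theorem. {\em Indag. Math.}, 10:449--458, 1999.

\bibitem{sw} P.~Scholze and J.~Weinstein. Moduli of $p$-divisible groups. {\em Camb. J. Math.}, 1:145--237, 2013.

\bibitem{zhu} X.~Zhu. Affine Grassmannians and the geometric Satake in mixed characteristic. {\em Ann. of Math.}, 185:403--492, 2017.

\end{thebibliography}

\end{document}
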